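# Affine pieces of strata of differentials, and the smooth locus of a family of reduced curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Yu decompose every projectivized stratum of holomorphic differentials into loci of smooth deformations of Gorenstein curve singularities with $\mathbb G_m$-action. We prove that every piece is affine, and that the boundary of its deformation-theoretic compactification is cut out by one weighted homogeneous equation. Affineness extends to non-Gorenstein singularities. In particular, the locus of pointed curves with a given Weierstrass semigroup is affine for every semigroup. These results follow from a general theorem: in any flat projective family of reduced curves over an affine base, the locus of smooth fibres is affine.

## 1. Introduction

Base schemes are separated and of finite type over $\mathbb C$, except for arcs $\operatorname{Spec}\mathbb C[[t]]$. Varieties may be reducible. We write $M_{g,n}$ for the coarse moduli space, and we assume $g\ge2$.

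### Previous results

Let $\mu=(m_1,\dots,m_n)$ with $m_i\geq 0$ and $\sum m_i=2g-2$. Let $\mathbb P\mathcal H(\mu)\subset M_{g,n}$ be the closed locus where $\sum m_ip_i$ is canonical. Chen and Yu attach to each of its points a Gorenstein curve singularity $Y$ with $\mathbb G_m$-action. Their main theorem [CY, Theorem 1.1], which extends work of Pinkham [Pi] and Looijenga [Lo], gives a decomposition
$$\mathbb P\mathcal H(\mu)=\bigsqcup_Y\mathbb P\mathcal H(\mu)_Y .$$
It describes each piece as the open set $\mathbb P\mathrm{Def}^-_s(Y)$ of smooth fibres in the projectivized negatively graded deformation space $\mathbb P\mathrm{Def}^-(Y)$. The following was known about the geometry of the pieces.

* The nonvarying strata, each of which is a single piece, are affine [C24]. With two possible exceptions, they are hypersurface complements in weighted projective spaces [CY, Theorem 1.2]. However, no nonhyperelliptic stratum of genus at least six is nonvarying [C26].
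* The tautological divisor class vanishes rationally on every piece [C26, Lemma 2.1]. This implies that the pieces are quasi-affine.
* The locus $M^H_{g,1}$ of pointed curves with Weierstrass semigroup $H$ contains no complete curve [EH]. For symmetric $H$, [CY, Theorem 1.7] gives an affineness criterion in terms of the boundary, and applies it in genus at most six. That paper ends by asking for a semigroup $H$ such that the boundary of $M^H_{g,1}$ is not of pure codimension one.
* The coarser strata of the Weierstrass flag are almost never affine [AM].

### New results

Put $\ell=\operatorname{lcm}(m_1+1,\dots,m_n+1)$. As in [CY], let $\chi_k$ be the character of $\mathbb G_m$ on the $k$-differentials of the projective completion of $Y$. Our first theorem strengthens [CY, Theorem 1.1] for every signature and every singularity.

**Theorem A.** *Let $Y$ be any singularity arising from $\mathbb P\mathcal H(\mu)$.*

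1. *The piece $\mathbb P\mathcal H(\mu)_Y$ is a locally closed affine subvariety of $M_{g,n}$.*
2. *Let $S$ be the reduced closure of $\mathrm{Def}^-_s(Y)$ in $\mathrm{Def}^-(Y)$. Then $S\setminus\mathrm{Def}^-_s(Y)$ is the zero set of one weighted homogeneous function. Thus $\mathbb P\mathrm{Def}^-_s(Y)$ is the complement of a hypersurface section in its closure. On the normalization of $S$, the function can be taken to have degree*
$$13\chi_1-\chi_2=12\chi_1-\ell\sum_i\frac{m_i(m_i+2)}{m_i+1}.$$

Affineness requires neither a differential nor the Gorenstein property. Fix any positive integers $a_1,\dots,a_n$. For a smooth pointed curve $(C,p_1,\dots,p_n)$ put
$$D_k=\sum_i\lfloor k/a_i\rfloor p_i,\qquad A_k=H^0(C,D_k),\qquad h(k)=\dim A_k .$$
Given nonzero tangent vectors $v_i$ at the $p_i$, leading Laurent coefficients give an embedding of graded rings
$$R=\bigoplus_{k\ge0}A_k/A_{k-1}\ \subset\ \bigoplus_i\mathbb C[t_i],\qquad \deg t_i=a_i. \tag{1}$$
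Let $\widetilde M^h$ be the reduced moduli space of triples $(C,(p_i),(v_i))$ with a given function $h$. Let $G_h$ be the projective variety of graded subrings of $\bigoplus_i\mathbb C[t_i]$ with $\dim R_k=h(k)-h(k-1)$.

**Theorem B.** *The morphism $\gamma:\widetilde M^h\to G_h$ defined by (1) is affine. For each $R\in G_h$, the locus in $M_{g,n}$ of pointed curves that give $R$ for some choice of tangent vectors is affine.*

**Corollary B1.** *For every numerical semigroup $H$ of genus $g$, the locus $M^H_{g,1}$ is affine, possibly empty. The boundary of each of its irreducible components in $\overline M_{g,1}$ is of pure codimension one.*

So the semigroup asked for in [CY] does not exist.

A *family of reduced curves* will mean a flat projective morphism $f:X\to S$ whose geometric fibres are reduced, connected and one-dimensional. Put $\lambda_1=\det Rf_*\mathcal O_X$. When the fibres are Gorenstein, put $\lambda_k=\det Rf_*\omega_{X/S}^k$ for $k\geq2$.

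**Theorem C.** *Let $X\to S$ be a family of reduced curves, and let $U\subset S$ be the open set of smooth fibres.*

1. *The inclusion $U\to S$ is an affine morphism. In particular, on each irreducible component of $S$ that meets $U$, the discriminant $S\setminus U$ is empty or of pure codimension one.*
2. *Suppose that the fibres are Gorenstein of genus at least two, that $S$ is reduced, and that $U$ is dense. Let $\Delta$ be the trivialization of $\lambda_1^{13}\otimes\lambda_2^{-1}$ over $U$ given by Mumford's isomorphism. Then some positive power of $\Delta$ extends to a regular section on $S$ whose zero set is exactly $S\setminus U$. If $S$ is normal, $\Delta$ itself extends.*

Purity of the discriminant was known for morphisms of smooth varieties [Do], for complete intersection singularities, and for space curves [vS]; see also [Kä]. Theorem C(1) makes no assumption on the base or on the singularities of the reduced fibres. Purity fails for flat families of surfaces, by an example of Mumford [Kä, §3].

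We do not claim that an entire varying stratum is affine. In general it is not even known whether such a stratum can contain a complete curve [Mul].

### Method

Vanishing of an ample class does not by itself give affineness, even when the boundary is divisorial. An example is $\mathbb A^2\setminus\{0\}$ inside the blow-up of $\mathbb P^2$ at $0$. One has to produce functions with poles along every approach to the boundary. We do this directly, without using the criterion of [CY].

We show that a Mumford form of high weight has a pole along every smoothing of a singular reduced curve, after a harmless double cover. The reason is that the constant $12$ in Mumford's formula exceeds the constant $8$ obtained by applying Riemann–Roch to half the canonical cycle of a surface singularity.

Several ingredients have precedents. Using half the canonical cycle is a standard device for bounding the geometric genus; here we control the rounding by averaging. For $\mathbb G_m$-equivariant Gorenstein smoothings, an estimate of this kind is in the proof of [C26, Lemma 2.1]. Formula (6) below is analogous to Laufer's formula [La]. Evaluating the Mumford form at tuples of points goes back to Beilinson and Manin [BM]. The normalization of formal parameters in §4 follows an idea of Polishchuk [Po].

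## 2. Mumford's isomorphism along an arc

Put $c_k=6k^2-6k+1=12\binom k2+1$. Mumford [Mum, Theorem 5.10] proved that on the stack of stable curves
$$\lambda_k\cong\lambda_1^{c_k}\otimes\mathcal O\Big(-\tbinom k2\,\partial\Big),\tag{2}$$
where $\partial$ is the boundary divisor. Fix such isomorphisms. For families of smooth curves they give isomorphisms $\mathsf M_k:\lambda_1^{c_k}\to\lambda_k$ compatible with base change. We set $\Delta=\mathsf M_2^{-1}$.

Throughout this section $O=\mathbb C[[t]]$, and $X\to\operatorname{Spec}O$ is a family of reduced curves of genus $g\ge2$ with smooth generic fibre. The surface $X$ is Cohen–Macaulay. Its smooth locus $j:X^\circ\hookrightarrow X$ over $O$ has finite complement, so $X$ is normal. For $k\ge2$ put
$$\omega^{[k]}=j_*\omega^k_{X^\circ/O},\qquad \lambda_k(X)=\det R\Gamma(X,\omega^{[k]}).$$
Put also $\lambda_1(X)=\det R\Gamma(X,\mathcal O_X)$. These are $O$-lattices in the corresponding lines of the generic fibre. Define the integer $d_k(X)$ by
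$$\mathsf M_k\big(\lambda_1(X)^{c_k}\big)=t^{-d_k(X)}\lambda_k(X).$$

**Proposition 1.** *Suppose that the special fibre $X_0$ is singular.*

1. *If every component of $X_0$ has positive geometric genus, then $d_{g+1}(X)>0$ and $H^1(X,\omega^{[g+1]})=0$.*
2. *If $X_0$ is Gorenstein, then $d_2(X)>0$.*

### Setup

The constructions above commute with the flat base change $t=s^N$, which multiplies $d_k$ by $N$. By semistable reduction [KKMS], we may therefore assume that $X$ has a resolution whose special fibre is reduced with simple normal crossings.

A $(-1)$-curve in such a fibre meets the rest of the fibre in one point, so contracting it preserves this property. Hence the special fibre $W_0$ of the *minimal* resolution $\pi:W\to X$ is reduced with simple normal crossings.

Write $W_0=\sum E_v$. Let $E$ be the sum of the $\pi$-exceptional components, and let $K$ be the class of $\omega_W:=\omega_{W/O}$. By minimality, $K\cdot E_v\ge0$ for exceptional $E_v$.

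The intersection form on exceptional divisors is negative definite. We use the standard negativity lemma: an exceptional $\mathbb R$-divisor that meets every exceptional curve nonpositively is effective.

Let $Z=\sum b_vE_v$ be the exceptional $\mathbb Q$-divisor with $(K+Z)\cdot E_v=0$ for all exceptional $E_v$. Then $b_v\ge0$, and $b_v=0$ for nonexceptional components. Put
$$e=-Z^2=K\cdot Z,\qquad b=\max_v b_v,\qquad \delta=\#\{\text{nodes of }W_0\},$$
$$p_g=\operatorname{length}R^1\pi_*\mathcal O_W,\qquad q_k=\operatorname{length}\big(\omega^{[k]}/\pi_*\omega_W^k\big).$$
Since $W_0\cdot E_v=0$ for all $v$, every vertical $\mathbb R$-divisor satisfies
$$\Big(\sum x_vE_v\Big)^2=-\sum_{\text{nodes}}(x_v-x_w)^2,\tag{3}$$
where $E_v$ and $E_w$ are the components through the node.

The first lemma is a standard vanishing theorem. We include its short proof.

**Lemma 2.** *Let $M$ be a line bundle on $W$, and let $\Theta$ be an exceptional $\mathbb R$-divisor with coefficients in $[0,1)$. Suppose that $(M-K-\Theta)\cdot E_v\ge0$ for every exceptional $E_v$. Then $H^1(G,M|_G)=0$ for every effective integral exceptional divisor $G$. Consequently $R^1\pi_*M=0$.*

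*Proof.* Let $G\neq0$. Write $G-\Theta=P-P'$, where $P$ and $P'$ are effective with no common component. Then $P$ has the same support as $G$, and
$$(\Theta-G)\cdot P=-P^2+P\cdot P'>0.$$
So some component $E_v$ of $G$ has $(\Theta-G)\cdot E_v>0$, and hence $(M-K-G)\cdot E_v>0$. By adjunction, $M(-G+E_v)|_{E_v}$ has degree greater than $2g(E_v)-2$, so its $H^1$ vanishes. Now use induction on $G$ and the exact sequence
$$0\to M(-G+E_v)|_{E_v}\to M|_G\to M|_{G-E_v}\to0.$$
The last assertion follows from the theorem on formal functions. ∎

Taking $\Theta=0$ gives $R^1\pi_*\omega_W^k=0$ for $k\ge1$.

**Lemma 3.** $d_k(X)=\binom k2\delta+c_kp_g-q_k$.

*Proof.* We first show that $d_k(W)=\binom k2\delta$. For the minimal regular model this follows from (2), since that model is a crepant resolution of the rational double points of the stable model.

The surface $W$ is obtained from the minimal regular model by repeatedly blowing up smooth points of the special fibre. One such blow-up adds one node and does not change $\lambda_1$. The direct image of the new $\omega^k$ is the old one, and its first higher direct image has length
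$$\sum_{i=1}^kh^1(\mathbb P^1,\mathcal O(-i))=\tbinom k2.$$
Thus the lattice $\lambda_k$ is multiplied by $t^{\binom k2}$, and $d_k$ increases by $\binom k2$. This proves the formula for $W$.

The Leray spectral sequence for $\pi$, together with $R^1\pi_*\omega_W^k=0$, gives
$$\lambda_1(X)=t^{-p_g}\lambda_1(W),\qquad \lambda_k(X)=t^{-q_k}\lambda_k(W).$$
The lemma follows. ∎

### Two estimates

We shall average over $u\in[0,1)$, using the identity $\int_0^1\lfloor x+u\rfloor\,du=x$. The difference $\lfloor x+u\rfloor-\lfloor y+u\rfloor$ takes at most two values, and they are consecutive integers. Its variance is therefore at most $1/4$. Hence
$$(x-y)^2\le\int_0^1\big(\lfloor x+u\rfloor-\lfloor y+u\rfloor\big)^2du\le(x-y)^2+\tfrac14.$$

For $s>0$ put $D_{s,u}=\sum_v\lfloor sb_v+u\rfloor E_v$. This is an effective integral exceptional divisor. By (3),
$$\int_0^1K\cdot D_{s,u}\,du=se,\qquad -s^2e-\frac\delta4\le\int_0^1D_{s,u}^2\,du\le-s^2e.\tag{4}$$

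**Lemma 4.** $8p_g+\delta\ge e+4b$.

*Proof.* Let $D=D_{1/2,u}$. Its largest coefficient is $m=\lfloor b/2+u\rfloor$. Since $t$ vanishes to order one along each $E_v$, the functions $1,t,\dots,t^{m-1}$ are linearly independent in $H^0(\mathcal O_D)$. Moreover $R^1\pi_*\mathcal O_W$ surjects onto $H^1(\mathcal O_D)$. Therefore
$$p_g\ge h^0(\mathcal O_D)-\chi(\mathcal O_D)\ge\lfloor b/2+u\rfloor+\tfrac12(D^2+K\cdot D).$$
Averaging and using (4) gives
$$p_g\ge\frac b2+\frac12\Big(-\frac e4-\frac\delta4+\frac e2\Big)=\frac b2+\frac{e-\delta}8.\qquad∎$$

**Lemma 5.** $q_k\le\frac12k(k+1)e$.

*Proof.* Let $D=D_{k,u}$. We first check that $\pi_*\omega_W^k(D)=\omega^{[k]}$.

Take a nonzero local section of $\omega^{[k]}$ and view it as a rational section of $\omega_W^k$. Its divisor is $G+G'$, where $G$ is exceptional and $G'$ is effective with no exceptional component. For exceptional $E_v$ we have
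$$(G+kZ)\cdot E_v=-G'\cdot E_v\le0.$$
Hence $G\ge-kZ$. As $G$ is integral, $G\ge-\lfloor kZ\rfloor\ge-D$. This proves one inclusion, and the other is clear. It follows that
$$q_k\le h^0\big(D,\omega_W^k(D)|_D\big).$$

Choose an effective horizontal divisor $\Gamma$ with $\Gamma\cdot E_v=K\cdot E_v$ for all exceptional $E_v$. This is possible because these numbers are nonnegative and, by Hensel's lemma, every smooth point of $W_0$ lies on a section. Put $M=\omega_W^k(D+\Gamma)$. A local equation of $\Gamma$ is a nonzerodivisor on $\mathcal O_D$, so $q_k\le h^0(M|_D)$.

Let $\Theta=D-kZ+(1-u)E$. Its coefficient along an exceptional $E_v$ is $1-\{kb_v+u\}$, where the braces denote the fractional part. For all but finitely many $u$, these coefficients lie in $(0,1)$. For exceptional $E_v$,
$$(M-K-\Theta)\cdot E_v=-(1-u)E\cdot E_v=(1-u)(W_0-E)\cdot E_v\ge0.$$
Lemma 2 gives $H^1(M|_D)=0$. Thus, for almost every $u$,
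$$q_k\le\chi(M|_D)=\big(k+\tfrac12\big)K\cdot D+\tfrac12D^2.$$
Averaging and using (4) gives
$$q_k\le\big(k+\tfrac12\big)ke-\tfrac12k^2e=\tfrac12k(k+1)e.\qquad∎$$

### Proof of Proposition 1

We have $\delta>0$. Otherwise $W_0$ would be smooth and irreducible, so $\pi$ would be an isomorphism and $X_0$ would be smooth.

If $b=0$, then $e=0$, and $q_k=0$ by Lemma 5. Lemma 3 then gives $d_k>0$ for all $k\ge2$. In proving positivity we may therefore assume $b>0$. By Lemma 4,
$$\delta+12p_g-e\ge4p_g+4b>0.\tag{5}$$

(1) Under this hypothesis, $K$ has nonnegative degree on every component of $W_0$. Hence $e=K\cdot Z\le(2g-2)b$. Lemmas 3 and 5 and inequality (5) give
$$d_k\ge\tbinom k2(\delta+12p_g-e)+p_g-ke\ \ge\ 2k(k-1)b-2k(g-1)b=2k(k-g)b.$$
This is positive for $k=g+1$.

The same nonnegativity of $K$ gives $H^1(W_0,\omega_{W_0}^k)=0$ for $k\ge2$, and hence $H^1(W,\omega_W^k)=0$. The group $H^1(X,\pi_*\omega_W^k)$ injects into the latter group and surjects onto $H^1(X,\omega^{[k]})$. So $H^1(X,\omega^{[k]})=0$.

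(2) Now $Z$ is integral and $\omega_W(Z)=\pi^*\omega_{X/O}$. Push forward the exact sequence
$$0\to\omega_W^2\to\pi^*\omega_{X/O}^2\to\omega_W^2(2Z)|_{2Z}\to0.$$
Since $R^1\pi_*\omega_W^2=0$, the last sheaf has $h^0=q_2$ and $h^1=p_g$. Its Euler characteristic is $-\frac12(4Z^2+2K\cdot Z)=e$. Thus $q_2=e+p_g$, and Lemma 3 gives
$$d_2=\delta+12p_g-e.\tag{6}$$
This is positive by (5). ∎

## 3. Proof of Theorem C

### Part (1)

The assertion is local on $S$. We work in an affine neighbourhood of a closed point $s$, and must show that $U$ is affine.

*Reduction.* Let $L$ be a sufficiently relatively ample line bundle. Choose a section of $L^6$ whose zero scheme on $X_s$ is reduced and lies in the smooth locus. After shrinking $S$, its zero scheme is étale over $S$ and lies in the smooth locus of $f$.

The double cover of $X$ branched along this divisor is again a family of reduced curves. A fibre of the new family is smooth exactly when the corresponding fibre of $X$ is smooth. Each component of each fibre of $X$ contains at least six branch points, so its preimage is irreducible of geometric genus at least two.

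We replace $X$ by this cover. We may then assume that the genus $g\geq2$ is constant and that all components of all fibres have positive geometric genus. We may also assume that $\lambda_1$ has a generator $\varepsilon$ on $S$.

*A finite set of functions.* Put $k=g+1$ and $r=(2k-1)(g-1)$. The section $\mathsf M_k(\varepsilon^{c_k})$ generates $\bigwedge^rf_*\omega^k$ over $U$.

Let $X^\circ$ be the smooth locus of $f$, and let $P$ be its $r$-fold fibre product over $S$. The map
$$\varphi_1\wedge\dots\wedge\varphi_r\longmapsto\det\big(\varphi_i(x_j)\big)$$
turns $\mathsf M_k(\varepsilon^{c_k})$ into a section $\Phi$ of $\omega^k\boxtimes\dots\boxtimes\omega^k$ over $P\times_SU$.

Cover $P$ by finitely many affine open sets $P_\alpha$, and trivialize this line bundle on each of them. Each $P_\alpha$ is flat over $S$, so flat base change gives
$$\mathcal O(P_\alpha\times_SU)=\mathcal O(P_\alpha)\otimes_{\mathcal O(S)}\mathcal O(U).$$
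On each chart, write $\Phi$ as a finite sum of elementary tensors. Let $F_1,\dots,F_N\in\mathcal O(U)$ be all the second factors that occur.

*Claim.* Let $\operatorname{Spec}O\to S$ be an arc whose generic point lies in $U$ and whose closed point does not. Then some $F_i$ has a pole along the arc.

Suppose not. Then the pullback of $\Phi$ is regular on all of $P\times_S\operatorname{Spec}O$.

Let $\varphi_1,\dots,\varphi_r$ be an $O$-basis of $H^0(X_O^\circ,\omega^k)=H^0(X_O,\omega^{[k]})$. By Proposition 1(1), their wedge product generates $\lambda_k(X_O)$. So the pullback of $\Phi$ is a unit times
$$t^{-d}\det\big(\varphi_i(x_j)\big),\qquad d=d_k(X_O)>0.$$

A section on $X_O^\circ$ that vanishes on the special fibre is divisible by $t$. Hence the restrictions of the $\varphi_i$ to that fibre are linearly independent. The fibre is reduced, so the determinant is nonzero at some $r$-tuple of its points. Thus $\Phi$ has a pole there, a contradiction. This proves the claim.

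*Conclusion.* The inclusion and the functions $F_i$ define an immersion $U\to S\times\mathbb A^N$, whose image is closed in $U\times\mathbb A^N$. Suppose the image were not closed in $S\times\mathbb A^N$. An arc through a boundary point, with generic point in the image, would then contradict the claim. So the immersion is closed, and $U$ is affine.

The purity statement follows because the complement of a nonempty affine open subset of an irreducible variety is empty or of pure codimension one [EGA, 21.12.7]. ∎

### Part (2)

The line bundles $\lambda_1$ and $\lambda_2$ commute with base change. Along an arc with generic point in $U$, the order of $\Delta$ is therefore $d_2$. By Proposition 1(2), this order is positive whenever the closed point lies outside $U$.

Suppose first that $S$ is normal. Using arcs transverse to the prime divisors in $S\setminus U$ at general points, we see that $\Delta$ has no divisorial pole. So $\Delta$ is regular. Every closed point of $S\setminus U$ is the centre of an arc with generic point in $U$, so $\Delta$ vanishes at that point.

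In general we may assume that $S=\operatorname{Spec}B$ and that the line bundle is trivialized. Let $I$ be the radical ideal of $S\setminus U$. By the normal case, applied to the normalization of $S$, the ring $B'=B[\Delta]$ is finite over $B$ and $\Delta\in\sqrt{IB'}$.

Since $\Delta$ is regular on $U$, the module $B'/B$ is supported on $V(I)$. Hence $I^mB'\subset B$ for some $m$. For large $N$ we get $\Delta^N\in I^{m+1}B'\subset I$. As $\Delta$ is invertible on $U$, the zero set of $\Delta^N$ is exactly $V(I)$. ∎

## 4. Proof of Theorem B

Let $L=\bigoplus_i\mathbb C((z_i))$, and give $t_i=z_i^{-1}$ degree $a_i$. For $k\in\mathbb Z$, let $L_k$ be the span of the monomials $t_i^{k/a_i}$ with $a_i\mid k$. Each monomial is supported on one branch; in particular, $t_i^0$ denotes the $i$th idempotent.

Formal parameters $z_i$ at $p_i$ with $dz_i(v_i)=1$ embed $A=\bigcup A_k$ in $L$. The subspace $A_k$ consists of the elements of degree at most $k$. Taking leading terms gives (1), which depends only on the $v_i$.

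We have $R_0=\mathbb C$. By Riemann–Roch, $R$ has colength $g+n-1$ in $\bigoplus_i\mathbb C[t_i]$, and $R_k=L_k$ whenever $\deg D_{k-1}>2g-2$. Thus $G_h$ is a closed subvariety of a finite product of Grassmannians.

The triples $(C,(p_i),(v_i))$ have no automorphisms and are parametrized by a variety $\widetilde M$. The subset $\widetilde M^h$ is locally closed. On it the $A_k$ form vector bundles $\mathcal A_k$ compatible with base change, so $\gamma$ is a morphism.

Let $V\subset G_h$ be an affine open set on which each $R_k\subset L_k$ has a constant complement $Q_k$. For $k<0$ we have $Q_k=L_k$. Such open sets cover $G_h$, so it suffices to show that $N=\gamma^{-1}(V)$ is affine. In Steps 1–3, $R$ denotes the universal graded ring over $\mathcal O(V)$. Each $R_k$ is a free $\mathcal O(V)$-module.

### Step 1. Every element of $R_k$ lifts to a global section of $\mathcal A_k$ on $N$

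For $j\ge1$, let $\mathfrak g_j$ be the span of the vector fields $z_i^{1+j/a_i}\,d/dz_i$ with $a_i\mid j$. These lower degrees by $j$. Applying a vector field and projecting along $R$ defines a map of finite free modules
$$\iota_j:\mathfrak g_j\otimes\mathcal O(V)\longrightarrow \mathcal E_j:=\bigoplus_k\operatorname{Hom}\big(R_k,Q_{k-j}\otimes\mathcal O(V)\big).$$

We claim that $\iota_j$ is injective at every closed point $R'\in V$. Otherwise some nonzero $\xi\in\mathfrak g_j$ preserves $R'$. Suppose its $i$th component is nonzero, and put $m=j/a_i$.

For large $c$ we have $t_i^{mc}\in R'$, and $\xi^c$ sends this element to a nonzero multiple of $t_i^0$. Since $R'_0=\mathbb C$, this forces $n=1$. If $m\ge2$, then $\xi^c$ sends $t_1^{mc-1}$ to a nonzero multiple of $t_1^{-1}\notin R'$. If $m=1$, then $R'=\mathbb C[t_1]$, which contradicts $g>0$. This proves the claim.

Since $V$ is affine, each $\iota_j$ has an $\mathcal O(V)$-linear left inverse $\sigma_j$.

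Locally on $N$, choose formal parameters with $dz_i(v_i)=1$. Each $r\in R_k$ then has a unique lift in $\mathcal A_k$ of the form
$$f_r=r+\sum_{j\ge1}\beta_j(r),\qquad \beta_j(r)\in Q_{k-j}\otimes\mathcal O_N.$$
It is obtained from any lift by successively subtracting elements of $\mathcal A_{k-1},\dots,\mathcal A_0$. We regard $\beta_j$ as a local section of $\mathcal E_j\otimes\mathcal O_N$.

Consider a nontrivial change of parameters that preserves the $v_i$. For a unique $j\geq 1$ and a nonzero $\xi\in\mathfrak g_j\otimes\mathcal O_N$, it acts on Laurent series as
$$1+\xi+(\text{terms lowering degree by more than }j).$$
It leaves $\beta_1,\dots,\beta_{j-1}$ unchanged and replaces $\beta_j$ by $\beta_j+\iota_j(\xi)$.

Successive corrections, which converge formally, therefore give parameters with $\sigma_j(\beta_j)=0$ for all $j$. The same transformation rule shows that these parameters are unique. Hence they glue over $N$, and so do the lifts $f_r$.

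### Step 2. The universal curve over $N$ comes from an affine base

The $\mathcal O(V)$-algebra $R$ is finitely generated, since $\bigoplus_i\mathcal O(V)[t_i]$ is finite over it. Choose

* homogeneous generators $x_1,\dots,x_m$ of positive degree;
* finitely many homogeneous polynomials $\rho_l$ that generate their relations;
* homogeneous polynomials $P_\alpha$ such that the $P_\alpha(x)$ form an $\mathcal O(V)$-basis of $R$.

Let $\mathbf f=(f_{x_1},\dots,f_{x_m})$. The sections $P_\alpha(\mathbf f)$ with $\deg P_\alpha\le k$ form a basis of $\mathcal A_k$. Therefore
$$\rho_l(\mathbf f)=\sum_{\deg P_\alpha<\deg\rho_l}u_{l\alpha}P_\alpha(\mathbf f),\qquad u_{l\alpha}\in\mathcal O(N).\tag{7}$$
Let $B\subset\mathcal O(N)$ be generated by the image of $\mathcal O(V)$ and the finitely many $u_{l\alpha}$. Then $S=\operatorname{Spec}B$ is reduced and of finite type.

Put $F_k=\bigoplus_{\deg P_\alpha\le k}B\,P_\alpha(\mathbf f)$. By (7) and induction on $k$, every polynomial in $\mathbf f$ over $B$ of weighted degree at most $k$ lies in $F_k$. Thus $F_kF_l\subset F_{k+l}$. The Rees algebra
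$$\mathcal R=\bigoplus_{k\ge0}F_k\tau^k$$
is finitely generated as a $B$-algebra and free as a $B$-module. It satisfies $\mathcal R/\tau\mathcal R=R\otimes_{\mathcal O(V)}B$.

Hence $X=\operatorname{Proj}\mathcal R$ is flat and projective over $S$. Its pullback to $N$ is $\operatorname{Proj}\bigoplus_k\mathcal A_k$, which is the universal curve.

At a closed point $s\in S$, the element $\tau$ is a nonzerodivisor of $\mathcal R_s$. The quotient $R_s=\mathcal R_s/\tau\mathcal R_s$ is one of the rings in $V$, so it is reduced of pure dimension one. Therefore the graded ring $\mathcal R_s$ is reduced and Cohen–Macaulay of dimension two. It follows that $X_s$ is a reduced connected curve.

By Theorem C, the open set $U\subset S$ of smooth fibres is affine. The natural map $N\to S$ factors through $U$.

### Step 3. The map $N\to U$ has a retraction

The projections $\mathcal R\to B[t_i]$ define disjoint sections $p_i$ of $X\to S$, whose union is the locus $\tau=0$.

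Fix $i$ and a large integer $c$. Choose homogeneous elements $y,w\in\mathcal R$ that reduce to $t_i^c$ and $t_i^{c-1}$ respectively. Then
$$\zeta_i=\tau^{a_i}w/y$$
is a regular function near $p_i$.

Let $s\in U$ be a closed point. Then $\mathcal R_s$ is a domain, and
$$\mathcal R_s[1/y]/(\tau)=\mathbb C[t_i,t_i^{-1}].$$
So the $\tau$-adic order defines a valuation on the function field of $X_s$, centred at $p_i$. A homogeneous element of $\mathcal R_s[1/y]$ that is not divisible by $\tau$ has degree in $a_i\mathbb Z$. Hence the valuation takes values in $a_i\mathbb Z$. Its value on $\zeta_i$ is $a_i$. It is therefore equal to $a_i\operatorname{ord}_{p_i}$, and $\zeta_i$ is a local parameter.

Let $\varphi\in F_k\otimes_B\mathbb C(s)$ have class $r\in (R_s)_k$. As a function on $X_s$, it has valuation at least $-k$. If $a_i\mid k$, the value of $\varphi\zeta_i^{k/a_i}$ at $p_i$ is the coefficient of $t_i^{k/a_i}$ in $r$.

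Thus $F_\bullet$ specializes to the pole-order filtration on $\mathcal O(X_s\setminus\{p_1,\dots,p_n\})$, and the ring (1) of $(X_s,(p_i),(\partial/\partial\zeta_i))$ is $R_s\in V$. The colength of $R_s$ shows that $X_s$ has genus $g$.

Since $U$ is reduced, these data define a morphism $U\to N$. Over $N$ we have $\zeta_i=z_i+O(z_i^2)$, so the composite $N\to U\to N$ is the identity. A section of a separated morphism is a closed immersion. Hence $N$ is closed in $U$, and so it is affine. This proves that $\gamma$ is affine.

### Step 4. Forgetting the tangent vectors

The torus $T=\mathbb G_m^n$ acts on $\widetilde M$ by rescaling the $v_i$. It has finite stabilizers, and the geometric quotient is $M_{g,n}$. The morphism $\gamma$ is equivariant for the corresponding rescaling of the $t_i$.

For $R\in G_h$, the orbit $T\cdot R$ is locally closed. It is affine because it is a quotient of a torus. So $\gamma^{-1}(T\cdot R)$ is affine. Its image in $M_{g,n}$, with reduced structure, is the spectrum of the ring of $T$-invariants of $\gamma^{-1}(T\cdot R)_{\mathrm{red}}$. This image is therefore affine, which completes the proof of Theorem B. ∎

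*Proof of Corollary B1.* Take $n=1$ and $a_1=1$. The ring (1) is the semigroup ring of the Weierstrass semigroup of $p_1$. So $M^H_{g,1}$ is affine by Theorem B, and hence so is each irreducible component. The statement about the boundary follows from [EGA, 21.12.7]. ∎

## 5. Proof of Theorem A

(1) Take $a_i=\ell/(m_i+1)$. By [CY, §2.1 and Theorem 2.6(ii), (v)], the singularity attached to a point of $\mathbb P\mathcal H(\mu)$ is the vertex of $\operatorname{Spec}R$, with $R$ as in (1).

We determine when two such rings give isomorphic singularities. Riemann–Roch gives $R_k=L_k$ for $k>\ell$, and the residue theorem gives $t_i^{m_i+1}\notin R$. So the conductor exponent on the $i$th branch is $m_i+2$.

An isomorphism of singularities lifts to the normalizations, where it has the form $t_i\mapsto c_it_{\sigma(i)}+\cdots$ with $c_i\ne0$. It preserves conductors, so the permutation $\sigma$ preserves $\mu$ and hence the weights. Passing to associated graded rings, we see that $t_i\mapsto c_it_{\sigma(i)}$ already carries one ring to the other.

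Thus an isomorphism class $Y$ corresponds to a single orbit $\Omega\subset G_h$ of the group generated by $T$ and the permutations that preserve $\mu$. This orbit is locally closed. It has finitely many connected components, each a $T$-orbit, so it is affine.

As in Step 4, the image of $\gamma^{-1}(\Omega)$ in $M_{g,n}$ is locally closed and affine. The piece $\mathbb P\mathcal H(\mu)_Y$ is the intersection of this image with the closed subvariety $\mathbb P\mathcal H(\mu)$. It is therefore affine.

(2) We use the following facts from [Pi] and [Lo, Appendix], recalled in [CY, §2.1]. The scheme $\mathrm{Def}^-(Y)$ is affine, and its coordinate ring is nonnegatively graded with degree-zero part $\mathbb C$. It carries an equivariant flat projective family whose central fibre is the projective completion of $Y$. The locus of smooth fibres is $\mathrm{Def}^-_s(Y)$.

The set of points whose fibre is reduced, connected and Gorenstein is open and invariant, and it contains the origin. It is therefore the whole base. So Theorem C(2) applies to $S$.

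By the graded Nakayama lemma, the equivariant line bundle $\lambda_1^{13}\otimes\lambda_2^{-1}$ on $S$ has a homogeneous generator $\varepsilon$. Its weight is determined by the character of the fibre at the origin, which is $13\chi_1-\chi_2$. The section $\Delta$ is invariant, because it is pulled back from the moduli stack of smooth curves. With the sign conventions of [CY], the function $F=\Delta/\varepsilon$ is thus homogeneous of degree $13\chi_1-\chi_2$.

By Theorem C(2), $F$ is regular on the normalization of $S$, and a power of $F$ is regular on $S$. In both cases the zero set is exactly the locus of singular fibres. The second expression for the degree follows from [CY, Theorem 2.6(iii) and Proposition 4.1(iv)]. ∎

For example, the singularity $E_6$ has $\mu=(4)$, $\ell=5$ and $\chi_1=8$. The formula gives $96-24=72$, the classical weighted degree of its discriminant. Theorem A(2) also covers the two obstructed strata $(2,2,2)^{\mathrm{odd}}$ and $(6,2)^{\mathrm{odd}}$, which are excluded from the hypersurface statement of [CY, Theorem 1.2]. Each is the complement of a hypersurface section in its closure in $\mathbb P\mathrm{Def}^-(Y)$. The characters computed in [CY, §5] give degrees $48$ and $352$ on the normalizations.
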